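\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\coRP}{\mathsf{coRP}}
\newcommand{\BPP}{\mathsf{BPP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\adv}{\mathrm{adv}}

\begin{document}
\title{No Complete Problem for Randomized Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that $\BPP$, the class of total two-party functions with efficient
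randomized protocols, has no complete problem. For every $U\in\BPP$ there is a
total $n$-bit function with a one-sided error protocol of cost $O(\log n)$ that
has no efficient protocol with oracle $U$, even a nondeterministic one. Such
results were known for particular oracles, and for the constant-cost analogue of
$\BPP$. Our proof adapts the stage argument with which G\"o\"os, Harms, Riazanov,
Sofronova, Sokolov, and Yuan separated randomized from pseudodeterministic
communication, and combines it with a zero-knowledge certificate that makes
promise violations rare.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two players can tell whether their $n$-bit strings are equal by comparing a few
bits of a random hash. Many other randomized protocols are this one in disguise:
they are deterministic protocols that call \textsc{Equality} as a subroutine. Some
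are not~\cite{CLV19}, but this might only mean that the wrong subroutine was
chosen.
\begin{center}
\emph{Does a single problem account for every use of randomness in communication?}
\end{center}
Babai, Frankl, and Simon~\cite{BFS86} set up the language for this question. Write
$\RR(f)$ for the public-coin communication complexity of $f$ with error $1/3$. The
class $\BPP$ consists of the families of \emph{total} functions
$f_n\colon\zo^n\times\zo^n\to\zo$ with $\RR(f_n)\le\mathrm{poly}\log n$. For
$\coRP$ the protocol must also accept every $1$-input with probability $1$, and
$\RP$ consists of the complements.

Let $U=(U_j)$ be a family of total functions. An \emph{oracle protocol of cost
$d$} is a deterministic protocol with at most $d$ steps. In each step, either a
player sends a bit, or both players learn $U_j(\alpha(x),\beta(y))$ for some
$j\le 2^d$ and some maps $\alpha,\beta$. The class $\PP^U$ consists of the families
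with oracle protocols of cost $d\le\mathrm{poly}\log n$, and $\NP^U$ allows an OR
of $2^d$ such protocols. A problem $U\in\BPP$ is \emph{complete} if
$\BPP\subseteq\PP^U$. This covers completeness under the many-one reductions
of~\cite{BFS86}, which make a single query.

We show that the answer to the question is \emph{no}.

\begin{theorem}\label{thm:main}
For every $U\in\BPP$ there is a family $F\in\coRP$, with protocols of cost
$O(\log n)$, such that $F\notin\NP^U$. In particular, none of $\BPP$, $\RP$, and
$\coRP$ has a complete problem.
\end{theorem}

(The statement about $\RP$ follows because $\PP^U$ is closed under complement.)

For \emph{partial} functions the answer is yes. By Newman's theorem~\cite{New91},
a randomized protocol is a vote among $O(n)$ deterministic protocols, with the
promise that the vote is not close, and evaluating such a vote is a complete
promise problem. If this problem could be extended to a total function in $\BPP$,
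the extension would be complete. G\"o\"os, Harms, Riazanov, Sofronova, Sokolov, and
Yuan~\cite{GHRSSY26} showed that no such extension exists. That removes the obvious
candidate, and Theorem~\ref{thm:main} removes all the others.

\subsection{Our techniques}

We prove a converse to the observation above: an oracle that is hard for the
\emph{total} functions in $\coRP$ would let us decide a gap problem consistently on
all inputs, including those that violate the promise. The method
of~\cite{GHRSSY26}, which builds on Gavinsky~\cite{Gav25}, shows that this is
impossible. It walks across the gap in many small stages, sprinkling a few 1s at a
time, and after each stage it uses totality to pass to a rectangle where the
function again has mostly the same value. We follow one slice of the input space
at a time, as Watson~\cite{Wat26} does. Our walk must start from an exponentially
small set of inputs, so we give a complete proof of the version we need.

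The main new step is the passage from total functions to a promise problem. We
attach to the gap problem a secret-shared \emph{certificate} that the promise
holds. It is checked with the tensor test of~\cite{ALMSS98}, run on shares as in a
fully linear PCP~\cite{BBCGI19}. Wang and Wu~\cite{WW26} recently used fully linear
PCPs to turn a gap problem into a total function. Our certificates are
deliberately unsound. Every input has \emph{fake} certificates, which the players
can generate without communication. Inputs that satisfy the promise also have
\emph{real} certificates, which are exponentially more numerous but look the same
to every short protocol. This design is inspired by trapdoor simulation in zero
knowledge~\cite{FLS99} and by lossy keys~\cite{PW08}, although no cryptographic
assumption is involved.

\subsection{History and Motivations}

The classes $\NP$ and $\mathsf{PP}$ have complete communication problems because
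every protocol of the right shape defines a function. A randomized protocol defines
a total function only if it has a gap on every input. To our knowledge, the
existence of a complete problem for $\BPP$ has been open since the class was
defined in~\cite{BFS86}.

Earlier work excluded particular oracles. Chattopadhyay, Lovett, and
Vinyals~\cite{CLV19} showed that \textsc{Equality} is not complete, and found an
infinite hierarchy of oracles above it. Pitassi, Shirley, and
Shraibman~\cite{PSS23} showed that $\BPP\not\subseteq\NP^{\textsc{Equality}}$. Wang
and Wu~\cite{WW26} found a total function in $\BPP$ without large monochromatic
rectangles, which excludes every oracle whose protocols produce such rectangles.
Theorem~\ref{thm:main} applies to all oracles in $\BPP$, including the hard
functions of these papers.

The closest general result is by Fang, Hambardzumyan, Harms, and
Hatami~\cite{FHHH24}, who proved that \emph{constant-cost} randomized communication
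has no complete problem. Their reductions make $O(1)$ queries. Their hard functions
are the $k$-\textsc{Hamming Distance} problems for constant $k$, which all lie in
$\PP^{\textsc{Equality}}$, so the result does not extend to $\BPP$.

For Turing machines, $\BPP$ has no complete set relative to some
oracle~\cite{HH88}, while a pseudodeterministic algorithm for estimating acceptance
probabilities would yield one~\cite{LOS21}. In the communication setting, our proof
runs an implication of the second kind backwards.

\subsection{Open Problems}

\paragraph{Constant-cost hard functions.}
Is some problem in $\BPP$ hard for all total functions of cost $O(1)$? Our
certificates are checked with $O(1)$ bits, and the $O(\log n)$ in
Theorem~\ref{thm:main} comes only from evaluating inner product gadgets.

\paragraph{Quantum communication.}
Does the class of total functions with efficient quantum protocols have a complete
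problem? Our stage argument relies on rectangles, and we know no quantum version.

\paragraph{Better exponents.}
We have not optimized the exponent $1/30$ in Theorem~\ref{thm:detailed} below. What
is its true value?

\section{Warm-Up and Proof Overview}

We identify functions with matrices. We call $f$ a \emph{submatrix} of $U$ if
$f(x,y)=U(\alpha(x),\beta(y))$ for some maps $\alpha,\beta$, not necessarily
injective. In that case $\RR(f)\le\RR(U)$. The transcript of a protocol determines
its output, so a deterministic protocol of cost $d$ accepts a disjoint union of at
most $2^d$ rectangles. Logarithms are base $2$.

Throughout, $k$ is a sufficiently large integer and
\[
m:=\lceil 100\log k\rceil,\qquad \ell:=km,\qquad t:=\ell^2 .
\]
We split $x,y\in\zo^\ell$ into $k$ blocks of $m$ bits. Let $z(x,y)\in\zo^k$ be the
string of inner products $\langle x_i,y_i\rangle\bmod 2$. Our gap problem is
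\[
g(x,y):=\begin{cases}
1&\text{if } z(x,y)=0^k,\\
0&\text{if } |z(x,y)|\ge k/2,\\
*&\text{otherwise.}
\end{cases}
\]
We call $(x,y)$ \emph{valid} if $g(x,y)\ne *$. Evaluating a few random blocks
solves $g$ with $O(m)$ bits and never rejects a $1$-input. The stage argument gives
the following.

\begin{lemma}[Spillover Lemma]\label{lem:spill}
Let $f\colon\zo^\ell\times\zo^\ell\to\zo$ be total, with $\RR(f)\le k^{0.3}$. If
$f$ accepts at least a $2^{-k^{0.3}}$ fraction of $g^{-1}(1)$, then it accepts some
input in $g^{-1}(0)$.
\end{lemma}

\subsection{Warm-Up: Oblivious Reductions}

Every submatrix of $g$ without $*$ entries is a total function with an efficient
protocol. So if $U$ is complete under many-one reductions, it contains all of them.
Suppose first that the reduction is \emph{oblivious}, meaning that one pair of maps
$\alpha,\beta$ serves for all these submatrices. Each valid entry is such a
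submatrix on its own. Hence $U(\alpha(x),\beta(y))$ is a total function that agrees
with $g$ on all valid inputs, and the Spillover Lemma gives $\RR(U)>k^{0.3}$.

A real reduction sees the whole matrix before it labels a row. The natural response
is to choose the submatrix at random and make it much larger than the labels. The
labels then cannot say much about the sample, so they should generalize to fresh
rows and columns, as in Occam's razor~\cite{BEHW87}.

For $g$ itself this fails, because $*$ entries are far more common than $1$
entries. A sample small enough to avoid the former contains none of the latter. We
need a problem that is as hard as $g$, but in which $*$ entries are the rarest kind.

\subsection{Proof Overview}

We prove the following quantitative statement.

\begin{theorem}\label{thm:detailed}
Let $n$ be sufficiently large and $c:=\lceil n^{1/30}\rceil$. Let $U$ be a total
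boolean matrix with at most $2^{2^c}$ rows and columns, and with $\RR(U)\le c$. Then
some total $F\colon\zo^n\times\zo^n\to\zo$ has a $\coRP$-protocol of cost
$O(\log n)$ and is not an OR of $2^c$ submatrices of $U$.
\end{theorem}

\noindent The proof has three parts.
\begin{enumerate}
\item \emph{Make $*$ entries rare.} Alice gets $(x,u)$ and Bob gets $(y,v)$. The new
problem $G$ equals $g(x,y)$ if $u+v$ is a certificate for $(x,y)$, and equals $0$
otherwise. Valid inputs have at least $2^t$ times as many certificates as invalid
ones. We take $F$ to be a random submatrix of $G$, about as large as it can be while
nearly avoiding $*$ entries.
\item \emph{Generalize.} If $U$ covers $F$, we obtain a total function that is
correct on almost all real certificates of every valid $(x,y)$.
\item \emph{Switch to fake certificates.} The function remains correct on fake
certificates, since short protocols cannot tell the difference. The players can
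generate these on their own for every $(x,y)$, valid or not. This gives a total
function of $(x,y)$ that contradicts the Spillover Lemma.
\end{enumerate}

\section{Proof of the Main Theorem}

We state the two remaining ingredients and then deduce both theorems. Put
\[
h:=4t^4+5t^2,\qquad p:=2^{3t^2-h}.
\]

\begin{lemma}[Certificate Lemma]\label{lem:cert}
There are sets $\cA_{x,y}\subseteq\F^h$, for $x,y\in\zo^\ell$, with the following
properties.
\begin{enumerate}
\item If Alice holds $(x,u)$ and Bob holds $(y,v)$, then ``$u+v\in\cA_{x,y}$'' has a
$\coRP$-protocol of cost $O(1)$.
\item If $(x,y)$ is invalid, then $|\cA_{x,y}|=p2^h$.
\item If $(x,y)$ is valid, there is a distribution $\rho_{x,y}$ on $\cA_{x,y}$ that
gives each point probability at most $2^{-t}/(p2^h)$. The \emph{real pair} for
$(x,y)$ is $(u,u+\pi)$, where $u\in\F^h$ is uniform and $\pi\sim\rho_{x,y}$ is
independent of $u$.
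\item There are a random seed $r$ and maps $u(x,r)$ and $v(y,r)$ such that, for every
valid $(x,y)$ and every rectangle in $\F^h\times\F^h$, the \emph{fake pair}
$(u(x,r),v(y,r))$ and the real pair land in the rectangle with probabilities that
differ by at most $2^{-t}$.
\end{enumerate}
\end{lemma}

\begin{definition}[Samples]
Let $G\colon\cX\times\cY\to\{0,1,*\}$. A \emph{$K$-sample} of $G$ is obtained by
choosing $\xi_1,\dots,\xi_K\in\cX$ and $\eta_1,\dots,\eta_K\in\cY$, forming the
matrix $(G(\xi_i,\eta_j))_{i,j}$, and replacing every row that contains a $*$ by a
row of zeros.
\end{definition}

\begin{lemma}[Generalization Lemma]\label{lem:gen}
Suppose at most a $p$ fraction of the entries of
$G\colon\cX\times\cY\to\{0,1,*\}$ are $*$. Let $V$ be a total matrix, and suppose
that $G$ and $V$ each have at most $e^{\Lambda/2}$ rows and columns, where
$\Lambda\ge1$. Let $0<\delta<1$ and $64\Lambda/\delta\le K\le\delta/(8p)$. If every
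$K$-sample of $G$ is a submatrix of $V$, then there are a submatrix
$f\colon\cX\times\cY\to\zo$ of $V$ and sets $\cX'\subseteq\cX$, $\cY'\subseteq\cY$
of density at least $1-\delta$ such that
\[
\big|\{(\xi,\eta)\in\cX'\times\cY' : f(\xi,\eta)\ne G(\xi,\eta)\}\big|
\le\frac{128\Lambda^2}{\delta^2K}\,|\cX||\cY| .
\]
\end{lemma}

We prove these in Sections~\ref{sec:cert} and~\ref{sec:gen}, and the Spillover Lemma
in Section~\ref{sec:stage}.

\begin{proof}[Proof of Theorem~\ref{thm:detailed} given Lemmas~\ref{lem:spill},
\ref{lem:cert}, and~\ref{lem:gen}]
Set
\[
\Lambda:=2^\ell,\qquad \delta:=2^{-6\ell},\qquad \theta:=2^{-4\ell},\qquad
K:=\frac{\delta}{8p}=2^{4t^4+2t^2-6\ell-3},
\]
where $k$ is the largest integer for which $\log K\le n$. Then $n=k^{8+o(1)}$, so
$c\le k^{0.3}-2$. Let $\cX=\cY=\zo^\ell\times\F^h$ and
\[
G((x,u),(y,v)):=\begin{cases}
g(x,y)&\text{if }u+v\in\cA_{x,y},\\
0&\text{otherwise.}
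\end{cases}
\]
By property~2, at most a $p$ fraction of the entries of $G$ are $*$.

\emph{Samples are easy.} Fix a $K$-sample of $G$. Alice rejects if her row was
replaced by zeros. Otherwise the players hold an entry of $G$ that is not $*$. They
run the protocol of property~1 and the protocol for $g$, and accept if both accept.
This is a $\coRP$-protocol of cost $O(m)=O(\log n)$. Duplicating rows and columns
turns the sample into an $n$-bit function. So it suffices to derive a contradiction
from the assumption that every $K$-sample is an OR of $2^c$ submatrices of $U$.

\emph{Generalizing.} Let $V$ be the matrix whose rows and columns are $2^c$-tuples
of rows and columns of $U$, and whose entry is the OR of the $2^c$ corresponding
entries of $U$. Every $K$-sample is a submatrix of $V$. Both $2^{2^{2c}}$ and
$2^{\ell+h}$ are at most $e^{\Lambda/2}$, so the Generalization Lemma applies. It
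gives sets $\cX',\cY'$ and a function $f=\bigvee_{w\le 2^c}f_w$, where each $f_w$ is
a submatrix of $U$. The number of pairs in $\cX'\times\cY'$ on which $f\neq G$ is at
most
\[
\frac{1024\,\Lambda^2p}{\delta^3}\cdot 2^{2\ell+2h}=2^{22\ell+10}\,p\,2^{2h}.
\]

\emph{Real pairs.} Fix a valid $(x,y)$ and let $(u,v)$ be its real pair. Then
$G((x,u),(y,v))=g(x,y)$. Each of $u$ and $v$ is uniform, so each of the events
$(x,u)\notin\cX'$ and $(y,v)\notin\cY'$ has probability at most $2^\ell\delta$. By
property~3, each value of $(u,v)$ has probability at most $2^{-t}/(p2^{2h})$.
Therefore
\begin{equation}\label{eq:real}
\Pr\big[f((x,u),(y,v))\ne g(x,y)\big]\le 2^{\ell+1}\delta+2^{22\ell+10-t}\le\theta .
\end{equation}

\emph{Fake pairs.} Define
\[
f_{w,r}(x,y):=f_w\big((x,u(x,r)),(y,v(y,r))\big).
\]
For each $w$ and $r$ this is a \emph{total} function of $(x,y)$ and a submatrix of
$U$. By repetition, $f_w$ has a protocol with error $\theta$ and cost
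$O(c\ell)\le t-4\ell$. Fix a valid $(x,y)$. Each deterministic protocol in the
support accepts a disjoint union of at most $2^{t-4\ell}$ rectangles. By property~4,
its acceptance probabilities on the real and fake pairs differ by at most $\theta$.
Hence the probabilities that $f_w=1$ on the real and fake pairs differ by at most
$3\theta$. Now choose $w$ uniformly at random. By~\eqref{eq:real},
\[
\Pr_{w,r}[f_{w,r}(x,y)=1]\;
\begin{cases}
\ \ge 2^{-c}(1-\theta)-3\theta\ge 2^{-c-1}&\text{if }g(x,y)=1,\\
\ \le 4\theta&\text{if }g(x,y)=0.
\end{cases}
\]

\emph{Fixing the seed.} Let $a$ be the \emph{fraction} of $g^{-1}(1)$ that $f_{w,r}$
accepts, and let $b$ be the \emph{number} of inputs in $g^{-1}(0)$ that it accepts.
Then
\[
\E_{w,r}[a-b]\ge 2^{-c-1}-2^{2\ell}\cdot4\theta\ge 2^{-c-2}.
\]
Fix $w$ and $r$ with $a-b\ge2^{-c-2}$. Since $a\le1$ and $b$ is a nonnegative
integer, we get $b=0$ and $a\ge 2^{-c-2}\ge2^{-k^{0.3}}$. But
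$\RR(f_{w,r})\le c\le k^{0.3}$, which contradicts the Spillover Lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U=(U_j)\in\BPP$. Fix a large $n$ and put $d:=\lceil 2^{\sqrt{\log n}}\rceil$.
Let $U^*$ be the block-diagonal matrix whose blocks are $U_1,\dots,U_{2^d}$ and the
$2\times2$ AND matrix. It has at most $2^{2^d+2}$ rows and columns. The players can
test whether their block numbers are equal and then run the protocol for that block,
so $\RR(U^*)\le d^{O(1)}$. Sending a bit is a query to AND, so every step of an
oracle protocol of cost $d$ is a query to $U^*$.

Next define a total matrix $U'$, using the complete binary tree of depth $d$. A row
of $U'$ assigns a row of $U^*$ to each internal node and a bit to each leaf. A column
assigns a column of $U^*$ to each internal node. To compute an entry, start at the
root, branch at each node according to the entry of $U^*$ named there, and output
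the bit at the leaf. Every function with an oracle protocol of cost at most $d$ is a
submatrix of $U'$. Moreover, $U'$ has at most $2^{2^{3d}}$ rows and columns, and
$\RR(U')\le d^{O(1)}=n^{o(1)}$.

Let $F_n$ be given by Theorem~\ref{thm:detailed} for $U'$. It is not an OR of $2^d$
functions with oracle protocols of cost $d$. Since $d$ eventually exceeds every
power of $\log n$, the family $(F_n)$ is not in $\NP^U$.
\end{proof}

\section{Certificates}\label{sec:cert}

We prove the Certificate Lemma. All matrices in this section are over $\F$.

\subsection{The Construction}

We first express the promise as the singularity of a matrix. This is the standard
translation of a branching program into a determinant~\cite{Val79}.

\begin{claim}\label{cl:matrix}
There are maps $M_A,M_B\colon\zo^\ell\to\F^{t\times t}$ such that
$M:=M_A(x)+M_B(y)$ is singular if and only if $(x,y)$ is valid.
\end{claim}
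\begin{proof}
Consider the layered branching program that reads the bits of $x$ and $y$
alternately. It remembers the last bit of $x$, the partial inner product of the
current block, and the number of completed blocks with inner product $1$. It has at
most $4(k+1)(2\ell+1)\le t$ nodes, and we add isolated nodes to make exactly $t$.
From each final node whose count is $0$ or at least $k/2$, add an edge back to the
start node.

An input $(x,y)$ selects at most one outgoing edge at each node. Let $T$ be the
adjacency matrix of the resulting graph, and let $M:=\mathrm{Id}+T$. Each row of $M$
depends on at most one player's input, so $M$ has the required form. Every cycle
uses a back edge and so passes through the start node. Hence there is a cycle
exactly when $(x,y)$ is valid. If there is no cycle, then $T$ is nilpotent and $M$
is invertible. If there is one, its indicator row vector $s$ satisfies $sT=s$, and
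so $sM=0$.
\end{proof}

For matrices $P$ and $Q$, write $P\otimes Q$ for the array of all products of an
entry of $P$ with an entry of $Q$. Define
\[
\cA_{x,y}:=\big\{(C,\,S,\,D,\,M\otimes C,\,S\otimes D)\;:\;
C,D\in\F^{t\times2t},\ S\in\F^{t\times t},\ MC=SD\big\}.
\]
These tuples have $5t^2+4t^4=h$ bits.

\paragraph{Property 1.}
Write $u+v=(C,S,D,H,H')$. The players hold additive shares of these five arrays and
of $M$, so they can evaluate any linear form in them with $O(1)$ bits. To test
$H=M\otimes C$, they pick random linear forms $\lambda,\lambda'$ and compare
$(\lambda\otimes\lambda')(H)$ with $\lambda(M)\lambda'(C)$. A nonzero bilinear form
over $\F$ is nonzero with probability at least $1/4$, so a false identity is caught
with at least that probability. They test $H'=S\otimes D$ in the same way. If both
identities hold, then $MC+SD$ is a fixed linear function of $(H,H')$, and they test
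that it vanishes using a random parity. Members of $\cA_{x,y}$ always pass. After
$O(1)$ repetitions, non-members are rejected with probability at least $2/3$.

\paragraph{Property 2.}
If $M$ is invertible, then $S$ and $D$ are arbitrary and determine $C$. So
$|\cA_{x,y}|=2^{3t^2}=p2^h$.

\subsection{Real and Fake Certificates}

Let $\mathcal K:=\{Z\in\F^{t\times2t}:MZ=0\}$. Choose $D\in\F^{t\times 2t}$,
$\Psi\in\F^{t\times t}$, and $Z\in\mathcal K$ uniformly and independently. Set
\begin{equation}\label{eq:cert}
C:=\Psi D+Z,\qquad S:=M\Psi .
\end{equation}
Then $MC=SD$, so this defines a distribution $\rho_{x,y}$ on $\cA_{x,y}$. Let
$\sigma_{x,y}$ be the distribution obtained by taking $Z=0$ instead.

\paragraph{Property 3.}
Suppose $M$ has a kernel of dimension $j\ge1$, and fix $D$. The map
$(\Psi,Z)\mapsto(C,S)$ is linear, on a space of dimension $t^2+2jt$. Its kernel is
$\{(\Psi,\Psi D):M\Psi=0\}$, which has dimension $jt$. So $(C,S)$ is uniform on a
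space of dimension $t^2+jt\ge t^2+t$. Each certificate therefore has probability at
most $2^{-2t^2}\cdot2^{-t^2-t}=2^{-t}/(p2^h)$.

\paragraph{Property 4.}
For fixed $\Psi$ and $D$, the certificate with $Z=0$ is
\[
(\Psi D,\ M\Psi,\ D,\ M\otimes\Psi D,\ M\Psi\otimes D).
\]
This is an affine function of $M=M_A(x)+M_B(y)$. So it equals $\pi_A+\pi_B$, where
$\pi_A$ depends only on $(x,\Psi,D)$ and $\pi_B$ only on $(y,\Psi,D)$. Let the seed
be $r=(\Psi,D,u_0)$, with $u_0\in\F^h$ uniform, and put
\[
u(x,r):=u_0+\pi_A,\qquad v(y,r):=u_0+\pi_B .
\]
The fake pair is then distributed as $(u,u+\pi)$, with $u$ uniform and
$\pi\sim\sigma_{x,y}$ independent of $u$. We compare the two distributions of $\pi$
against parities.

\begin{claim}\label{cl:bias}
For all $x,y$ and every linear form $\lambda$ on $\F^h$,
\[
\Big|\E_{\pi\sim\rho_{x,y}}(-1)^{\lambda(\pi)}
-\E_{\pi\sim\sigma_{x,y}}(-1)^{\lambda(\pi)}\Big|\le2^{-t}.
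\]
\end{claim}
\begin{proof}
Since $M$ is fixed, we can write $\lambda(\pi)=\lambda_1(C)+\lambda_2(S,D)$, where
$\lambda_1$ is a fixed linear form and $\lambda_2$ is some function. If $\lambda_1$
vanishes on $\mathcal K$, then $Z$ has no effect and the two expectations are equal.

Otherwise, averaging over $Z$ shows that the first expectation is $0$. The space
$\mathcal K$ is spanned by the matrices $ea^{\top}$ with $Me=0$ and $a\in\F^{2t}$.
So there are $e\in\ker M$ and a nonzero $b\in\F^{2t}$ such that
$\lambda_1(ea^{\top})=a^{\top}b$ for all $a$. In the definition of $\sigma_{x,y}$,
replace $\Psi$ by $\Psi+e\phi^{\top}$, for an independent uniform $\phi\in\F^t$. The
distribution stays the same. The matrix $S$ does not change, and $\lambda(\pi)$
changes by $\lambda_1(e\phi^{\top}D)=\phi^{\top}Db$. Averaging over $\phi$ gives $0$
unless $Db=0$, which has probability $2^{-t}$.
\end{proof}

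It is known that security against parities gives security against communication
between additive shares (see~\cite{GIMSS16}). Explicitly, for $X,Y\subseteq\F^h$ and
uniform $u$,
\[
\Pr[u\in X,\ u+\pi\in Y]
=\sum_\lambda\widehat{1_X}(\lambda)\,\widehat{1_Y}(\lambda)\,
\E_\pi(-1)^{\lambda(\pi)} .
\]
By Cauchy--Schwarz and Parseval,
$\sum_\lambda|\widehat{1_X}(\lambda)\widehat{1_Y}(\lambda)|\le1$. So
Claim~\ref{cl:bias} gives property~4, and the Certificate Lemma is proved.

\section{Generalizing from a Sample}\label{sec:gen}

\begin{proof}[Proof of the Generalization Lemma]
Put $s:=\lfloor\delta K/(16\Lambda)\rfloor\ge\delta K/(32\Lambda)$ and
$\varepsilon:=2\Lambda/s$. Then $2\varepsilon/\delta\le128\Lambda^2/(\delta^2K)$.

A \emph{labeled row} is a pair $(\xi,a)$, where $\xi\in\cX$ and $a$ is a row of $V$.
Labeled columns $(\eta,b)$ are defined in the same way. There are at most
$e^\Lambda$ of each. We say that $(\xi,a)$ and $(\eta,b)$ \emph{clash} if
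$G(\xi,\eta)\ne V(a,b)$.

A \emph{guide} is a sequence $\Gamma$ of $s$ labeled columns. There are at most
$e^{\delta K/16}$ guides. Each guide determines the following objects, which do not
depend on any sample.
\begin{itemize}
\item The set $\cX_\Gamma$ consists of those $\xi$ that have a label $a$ for which
$(\xi,a)$ clashes with no member of $\Gamma$. Let $a_\Gamma(\xi)$ be the first such
label, and an arbitrary label if there is none.
\item For $\eta\in\cY$, let $b_\Gamma(\eta)$ be the first label $b$ that minimizes
\[
\Pr_{\xi\sim\cX}\big[\xi\in\cX_\Gamma\text{ and }(\xi,a_\Gamma(\xi))
\text{ clashes with }(\eta,b)\big],
\]
and call the minimum $\mathrm{err}_\Gamma(\eta)$. Let
$\cY_\Gamma:=\{\eta:\mathrm{err}_\Gamma(\eta)\le2\varepsilon/\delta\}$.
\end{itemize}
The function $f(\xi,\eta):=V(a_\Gamma(\xi),b_\Gamma(\eta))$ differs from $G$ on at
most $(2\varepsilon/\delta)|\cX||\cY|$ pairs in $\cX_\Gamma\times\cY_\Gamma$. So it
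suffices to find a guide for which both $\cX_\Gamma$ and $\cY_\Gamma$ have density
at least $1-\delta$.

\emph{Choosing the sample.} Draw $\xi_1,\dots,\xi_K$ and $\eta_1,\dots,\eta_K$
uniformly and independently. We claim that with positive probability:
\begin{enumerate}
\item[(i)] At most $\delta K/2$ rows of the matrix $(G(\xi_i,\eta_j))$ contain
a~$*$.
\item[(ii)] For every guide $\Gamma$, if $\cX_\Gamma$ has density below $1-\delta$,
then $\xi_i\notin\cX_\Gamma$ for more than $\delta K/2$ indices $i$. The same holds
for $\cY_\Gamma$ and the $\eta_j$.
\end{enumerate}
The expected number of $*$ entries is at most $K^2p\le\delta K/8$, so (i) fails with
probability at most $1/4$. By the Chernoff bound and a union bound, (ii) fails with
probability at most $2e^{\delta K/16}e^{-\delta K/8}\le2e^{-4}$. Fix a draw that
satisfies both. By assumption, its $K$-sample equals $V(\alpha(i),\beta(j))$ for
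some maps $\alpha,\beta$.

\emph{Choosing the guide.} Form $\Gamma$ by drawing $s$ of the $K$ labeled columns
$(\eta_j,\beta(j))$ uniformly and independently. Call a labeled row \emph{bad} if it
clashes with more than $\varepsilon K$ of these $K$ columns. A bad labeled row
clashes with no member of $\Gamma$ with probability at most
$e^{-\varepsilon s}=e^{-2\Lambda}$. By a union bound, we can fix $\Gamma$ so that
every bad labeled row clashes with some member of it. In particular,
$(\xi,a_\Gamma(\xi))$ is not bad for any $\xi\in\cX_\Gamma$.

If row $i$ contains no $*$, then $(\xi_i,\alpha(i))$ clashes with none of the $K$
columns, so $\xi_i\in\cX_\Gamma$. By (i) and (ii), $\cX_\Gamma$ has density at least
$1-\delta$. Next, using $\beta(j)$ as a candidate label for $\eta_j$ gives
$\sum_j\mathrm{err}_\Gamma(\eta_j)\le\varepsilon K$. So $\eta_j\notin\cY_\Gamma$ for
at most $\delta K/2$ indices $j$. By (ii), $\cY_\Gamma$ also has density at least
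$1-\delta$.
\end{proof}

\section{Walking Across the Gap}\label{sec:stage}

It remains to prove the Spillover Lemma. The plan, with its Stage Lemma and
Closeness Lemma, is that of~\cite{Gav25,GHRSSY26}, in the slice-by-slice form
of~\cite{Wat26}. Structured rectangles, and partitions into them, come
from~\cite{GLMWZ16}. We prove closeness by the polynomial method~\cite{NS94}. This
loses in the exponent, but it works in every stage, so we need not distinguish safe
stages from unsafe ones.

\subsection{Structured Rectangles}

For a set $R$ of inputs and $z\in\zo^k$, let $R_z:=\{(x,y)\in R:z(x,y)=z\}$. For
$J\subseteq[k]$, write $x_J$ for the blocks of $x$ indexed by $J$, and let
$\chi_J(z):=(-1)^{\sum_{i\in J}z_i}$.

\begin{definition}[Structured Rectangles]
A nonempty rectangle $R=X\times Y$ is \emph{$I$-structured} if $x_I$ and $y_I$ are
constant on $R$ and, for every nonempty $J\subseteq[k]\setminus I$, no value of
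$x_J$ or of $y_J$ has probability above $2^{-0.9m|J|}$ under the uniform
distribution on $R$. A string $z$ is \emph{compatible} with $R$ if $z_I$ equals the
constant value of $z(x,y)_I$ on $R$.
\end{definition}

Let $R$ be $I$-structured, let $Q\subseteq R$ be a rectangle, and let
$J\subseteq[k]\setminus I$ be nonempty. Then
\begin{equation}\label{eq:lindsey}
\Big|\E_{(x,y)\sim R}\big[1_Q(x,y)\,\chi_J(z(x,y))\big]\Big|
\le2^{-0.4m|J|}\le k^{-40|J|}.
\end{equ}
Indeed, the expectation has the form $a^{\top}Hb$. Here $H$ is the Hadamard matrix
of order $2^{m|J|}$, which has norm $2^{0.5m|J|}$. The vectors $a,b$ are
nonnegative, with sum at most $1$ and entries at most $2^{-0.9m|J|}$, so each has
norm at most $2^{-0.45m|J|}$. Taking $Q=R$ and using Fourier inversion, we get for
every compatible $z$ that
\begin{equation}\label{eq:balanced}
|R_z|\in(1\pm0.01)\cdot2^{-(k-|I|)}\,|R| .
\end{equation}

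\begin{lemma}[Partition Lemma]\label{lem:part}
Let $Q$ be a nonempty rectangle on which $x_I$ and $y_I$ are constant. Then $Q$ can
be partitioned into rectangles $P$, each $I_P$-structured for some $I_P\supseteq I$,
such that
\[
\sum_P2^{-1.95m|I_P\setminus I|}\le2 .
\]
\end{lemma}
\begin{proof}
We use induction on $k-|I|$. If $I=[k]$, then $Q$ is already structured. Otherwise,
repeat the following while the remaining rectangle $X\times Y$ is nonempty and not
$I$-structured. Some value of, say, $x_J$ is taken on a set $X'$ with
$|X'|>2^{-0.9m|J|}|X|$, where $J$ is nonempty and disjoint from $I$. Remove
$X'\times Y$ and split it according to $y_J$ into at most $2^{m|J|}$ nonempty
rectangles. Partition each of these by induction, with $I\cup J$ in place of $I$.
Whatever remains at the end forms one part, with $I_P=I$.

A step with $|J|=j$ removes more than a $2^{-0.9mj}$ fraction of the remaining
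rectangle, whose size starts at no more than $2^{2mk}$. So there are at most
$2mk\cdot2^{0.9mj}$ such steps. The sum is therefore at most
\[
1+\sum_{j\ge1}2mk\cdot2^{0.9mj}\cdot2^{mj}\cdot2^{-1.95mj}\cdot2
\le1+4mk\sum_{j\ge1}k^{-5j}\le2 .\qedhere
\]
\end{proof}

\subsection{Closeness Lemma}

Let $R$ be $I$-structured and let $z$ be compatible with it. To \emph{sprinkle at
rate $\gamma$} means to change each $0$ of $z$ outside $I$ to a $1$, independently
with probability $\gamma$. The result $z'$ is again compatible with $R$.

\begin{lemma}[Closeness Lemma]\label{lem:close}
Let $\Pi$ be a deterministic protocol of cost at most $d$, where $d\ge1$, and
sprinkle at rate $\gamma=1/(100d^2)$. Then
\[
\Big|\E_{z'}\ \Pr_{R_{z'}}[\Pi=1]-\Pr_{R_z}[\Pi=1]\Big|\le0.06 .
\]
\end{lemma}
\begin{proof}
Regard the compatible strings $w$ as points of $\zo^{[k]\setminus I}$, and put
\[
q(w):=2^{k-|I|}\,|R_w\cap\Pi^{-1}(1)|/|R| .
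\]
By~\eqref{eq:balanced}, $q(w)$ is within $0.01$ of $\Pr_{R_w}[\Pi=1]$. The Fourier
coefficients of $q$ are $\widehat q(J)=\E_R[\Pi(x,y)\chi_J(z(x,y))]$.
Applying~\eqref{eq:lindsey} to each accepting leaf gives
\[
\sum_{|J|>d}|\widehat q(J)|\le\sum_{j>d}k^j\,2^d\,k^{-40j}\le0.01 .
\]
So the truncation $\tilde q$ of $q$ to degree $d$ is within $0.02$ of
$\Pr_{R_w}[\Pi=1]$ at every $w$. The expectation of $\tilde q(z')$, as a function of
the sprinkling rate, is a polynomial of degree at most $d$ that maps $[0,1]$ into
$[-0.02,1.02]$. By Markov's inequality for polynomials, its derivative on $[0,1]$ is
at most $1.04d^2$ in absolute value. The difference in the statement is thus at most
$0.04+1.04\gamma d^2\le0.06$.
\end{proof}

\subsection{Stage Lemma}

Fix the total function $f$ of the Spillover Lemma and put $c:=\lceil k^{0.3}\rceil$.
By repetition, $f$ has a protocol with error $0.01$ and cost at most $d$, where
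$d=\Theta(c)$. Put $\gamma:=1/(100d^2)$. For a set $P$ of inputs, define
\[
\adv_z(P):=|P_z\cap f^{-1}(1)|-|P_z\cap f^{-1}(0)| ,
\]
which is additive over disjoint sets. A \emph{state} is a triple $(R,I,z)$ in which
$R$ is $I$-structured and $\adv_z(R)>0$. In particular, $z$ is compatible with $R$.
The \emph{potential} of the state is
\[
\Phi(R,I,z):=\adv_z(R)\cdot2^{1.95m|I|}\cdot2^{-(2m-1)k}.
\]
By~\eqref{eq:balanced}, $\adv_z(R)\le1.01\cdot2^{(2m-1)(k-|I|)}$. Hence
\begin{equation}\label{eq:pot}
\Phi(R,I,z)\le1.01\cdot2^{-(0.05m-1)|I|}\le2^{1-|I|}.
\end{equation}
So a state with large potential has few fixed blocks.

We also note a consequence of the Partition Lemma. Suppose $x_I$ and $y_I$ are
constant on a rectangle $Q$, and $\adv_z(Q)>0$. Then some part $P$ satisfies
\begin{equation}\label{eq:piece}
\adv_z(P)\cdot2^{1.95m|I_P\setminus I|}\ge\adv_z(Q)/2 ,
\end{equation}
since otherwise the advantages of the parts would sum to less than $\adv_z(Q)$.

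\begin{lemma}[Stage Lemma]\label{lem:stage}
Let $(R,I,z)$ be a state in which $z$ has at least $k/4$ zeros outside $I$. Then
there is a state $(R',I',z')$ with
\[
|z'|\ge|z|+\gamma k/8\qquad\text{and}\qquad
\Phi(R',I',z')\ge2^{-d-3}\,\Phi(R,I,z).
\]
\end{lemma}
\begin{proof}
Let $\nu_0$ be uniform on $R_z$. Let $\nu_1$ be obtained by sprinkling at rate
$\gamma$ and then choosing a uniform element of $R_{z'}$. Since $f$ is total, its
protocol has error at most $0.01$ on every input. So we can fix its coins to get a
deterministic $\Pi$ with error at most $0.01$ on $\frac12(\nu_0+\nu_1)$, and hence
at most $0.02$ on each of $\nu_0$ and $\nu_1$.

Since $\adv_z(R)>0$, we have $\Pr_{\nu_0}[\Pi=1]\ge0.48$. By the Closeness Lemma,
$\Pr_{\nu_1}[\Pi=1]\ge0.42$. Therefore
\[
\E_{z'}\left[\frac{\adv_{z'}(R\cap\Pi^{-1}(1))}{|R_{z'}|}\right]
=\Pr_{\nu_1}[\Pi=1]-2\Pr_{\nu_1}[\Pi=1\wedge f=0]\ge0.38 .
\]
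The number of sprinkled 1s is binomial with mean at least
$\gamma k/4=\Omega(k^{0.4})$. So it is below $\gamma k/8$ with probability at most
$0.01$. The ratio inside the expectation is at most $1$, so we can fix $z'$ with
$|z'|\ge|z|+\gamma k/8$ for which the ratio is at least $0.37$.

Some accepting leaf of $\Pi$ then meets $R$ in a rectangle $Q$ with
\[
\adv_{z'}(Q)\ge0.37\cdot2^{-d}|R_{z'}|\ge0.36\cdot2^{-d}|R_z|
\ge0.36\cdot2^{-d}\adv_z(R),
\]
where the middle step uses~\eqref{eq:balanced}. Let $P$ be the part of $Q$ given
by~\eqref{eq:piece} for $z'$. Then $(P,I_P,z')$ is the required state.
\end{proof}

\begin{proof}[Proof of the Spillover Lemma]
We first find an initial state. The set $g^{-1}(1)$ consists of the inputs with
$z(x,y)=0^k$, and it has size at least $2^{(2m-1)k}$. Reduce the error of the
protocol for $f$ to $2^{-c-1}$, at cost $d_0=O(c^2)$. Fix its coins to get a
deterministic $\Pi$ with error at most $2^{-c-1}$ under the uniform distribution on
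$g^{-1}(1)$. Under that distribution,
\[
\frac{\adv_{0^k}(\Pi^{-1}(1))}{|g^{-1}(1)|}=\Pr[f=1]-\Pr[\Pi\ne f]\ge2^{-c-1}.
\]
Take the accepting leaf with the largest advantage, and apply~\eqref{eq:piece} with
$I=\emptyset$. This gives a state with $z=0^k$ and potential at least
$2^{-c-2-d_0}$.

Now apply the Stage Lemma as long as $|z|<k/2$. There can be at most
$4/\gamma=400d^2$ stages. So the potential is always at least
\[
2^{-c-2-d_0-400d^2(d+3)}=2^{-O(k^{0.9})}.
\]
By~\eqref{eq:pot}, we always have $|I|=O(k^{0.9})\le k/4$. Thus, while $|z|<k/2$,
there are at least $k/4$ zeros outside $I$, and the Stage Lemma applies. The process
ends in a state with $|z|\ge k/2$ and $\adv_z(R)>0$. Then $R_z$ contains an input
that $f$ accepts, and this input lies in $g^{-1}(0)$.
\end{proof}

\appendix
\section{Appendix: Oracle Size and Explicitness}

Theorem~\ref{thm:detailed} bounds the size of $U$, and its hard function is not
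explicit. Both features are necessary.

\begin{proposition}
Let $\mathcal F$ be a set of total $n$-bit functions with $\RR(f)\le c$ for all
$f\in\mathcal F$. Then some total matrix $U$ with $|\mathcal F|\cdot2^n$ rows and
columns, and with $\RR(U)=O(c+1)$, has every $f\in\mathcal F$ as a submatrix.
\end{proposition}
\begin{proof}
Place the members of $\mathcal F$ on the diagonal of a block matrix. The players
test equality of their block numbers and then run the protocol for that block.
\end{proof}

Taking all functions of cost at most $c$ shows that the size bound $2^{2^c}$ in
Theorem~\ref{thm:detailed} cannot be raised to $2^{2^{3n}}$. Taking those that also
have circuits of size $s$ gives an oracle whose inputs have $O(n+s\log s)$ bits. So
a function that defeats this oracle, for $s=2^{c/2}$, needs circuits of size
$2^{n^{\Omega(1)}}$, even though it has a protocol of cost $O(\log n)$.

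\end{document}
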